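\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\on}{\operatorname}
\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\bC}{\mathbb C}
\newcommand{\bD}{\mathbb D}
\newcommand{\bP}{\mathbb P}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\mC}{\mathcal C}
\newcommand{\mE}{\mathcal E}
\newcommand{\mF}{\mathcal F}
\newcommand{\mG}{\mathcal G}
\newcommand{\mH}{\mathcal H}
\newcommand{\mI}{\mathcal I}
\newcommand{\mK}{\mathcal K}
\newcommand{\mL}{\mathcal L}
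\newcommand{\mM}{\mathcal M}
\newcommand{\mO}{\mathcal O}
\newcommand{\mP}{\mathcal P}
\newcommand{\mS}{\mathcal S}
\newcommand{\mW}{\mathcal W}
\newcommand{\mX}{\mathcal X}
\newcommand{\mY}{\mathcal Y}
\newcommand{\frakA}{\mathfrak A}
\newcommand{\frakp}{\mathfrak p}
\newcommand{\GL}{\on{GL}}
\newcommand{\Loc}{\on{Loc}}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\End}{\on{End}}
\newcommand{\Spec}{\on{Spec}}
\newcommand{\Sym}{\on{Sym}}
\newcommand{\Whit}{\on{Whit}}
\newcommand{\Wh}{\on{Wh}}
\newcommand{\RS}{\on{RS}}
\newcommand{\pr}{\on{pr}}
\newcommand{\sHom}{\mathcal Hom}
\newcommand{\sfs}{\mathsf s}
\newcommand{\sft}{\mathsf t}

\begin{document}

\title{The Emerton--Helm sheaf and chains of Langlands parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Zhu's conjecture that the Emerton--Helm sheaf, which interpolates the local Langlands correspondence for $\GL_n$ over a $p$-adic field, is the direct image of the dualizing complex of the derived stack of chains $V_1\to\cdots\to V_n$ of representations of the Weil group. The result holds for all $n$, with coefficients in $W(\overline{\mathbb F}_\ell)$ for every $\ell\neq p$. We deduce it from a spectral description of restriction from $\GL_n$ to $\GL_{n-1}$, which also computes the local Rankin--Selberg period in terms of its $L$-sheaf.
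\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The categorical local Langlands program predicts that the representation theory of a $p$-adic group is encoded in one sheaf on its stack of Langlands parameters, the sheaf attached to the regular representation \cite{Z20,Hel,FS}. For $G_n=\GL_n(F)$, with $F$ a $p$-adic field, the candidate for this sheaf is the family $\frakA_n$ of Emerton--Helm \cite{EH}, constructed by Helm and Helm--Moss \cite{He16,He20,HM} on the stack $\Loc_n$ of $n$-dimensional representations of the Weil group. It is defined as a quotient of a base change of the Gelfand--Graev representation, and this definition says little about its geometry. Guided by a conjecture of Braverman--Finkelberg \cite{BF} in the local geometric Langlands program, Zhu conjectured in \cite[\S 4.5]{Z20} that $\frakA_n$ is given by a formula in which the $p$-adic group does not appear. In a related direction, the relative Langlands duality of Ben-Zvi--Sakellaridis--Venkatesh \cite{BZSV} predicts formulas of the same kind for the spaces of functions on spherical varieties. Takaya--Lin \cite{TL} formulated this prediction over local fields. Following the geometric work of Feng--Wang \cite{FW}, they treated the Tate period for $\GL_1$ and, assuming the categorical correspondence, the Hecke period for $\GL_2$, with coefficients of characteristic zero.

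In this article, we prove Zhu's conjecture, together with the corresponding statement for the Rankin--Selberg period of $G_{n-1}\times G_n$. Let $\mW_n$ be the derived stack of chains $V_1\to V_2\to\cdots\to V_n$, where $V_i\in\Loc_i$ and the arrows are arbitrary equivariant linear maps, and let $\pr_n:\mW_n\to\Loc_n$ be the projection. Let
\[
\Loc_{n-1}\xleftarrow{\ \sfs\ }\mH\xrightarrow{\ \sft\ }\Loc_n
\]
be the derived stack of single arrows $V_{n-1}\to V_n$.

\begin{theorem}\label{T: main}
Let the coefficient ring be $\La=W(\overline{\mathbb F}_\ell)$, for any prime $\ell\neq p$, and let $n\geq 1$.
\begin{enumerate}
\item The Rankin--Selberg zeta integrals define a $G_{n-1}$-equivariant isomorphism
\[
\frakA_n\cong \sft_*\sfs^!\frakA_{n-1}.
\]
\item These isomorphisms compose to an isomorphism $\frakA_n\cong (\pr_n)_*\omega_{\mW_n}$.
\end{enumerate}
\end{theorem}

All functors here are derived. The stack $\mW_n$ is not quasi-smooth for $n\geq 2$, and $\pr_n$ is neither proper nor representable, so part of the assertion is that $(\pr_n)_*\omega_{\mW_n}$ lies in degree zero. Theorem \ref{T: main} implies that, for pro-$p$ open subgroups $K\subset G_n$ and $K'\subset G_{n-1}$,
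\begin{equation}\label{E: intro period}
C_c(K'\backslash G_n/K,\La)\cong R\Hom\bigl(\bD\frakA_{n-1}^{K'}\boxtimes\frakA_n^K,\ (\sfs,\sft)_*\omega_{\mH}\bigr),
\end{equation}
where $\bD$ is Grothendieck--Serre duality (Theorem \ref{T: period}). The complex $(\sfs,\sft)_*\omega_{\mH}$ is the $L$-sheaf of the Rankin--Selberg representation. So \eqref{E: intro period} is the part of the period conjecture of \cite{BZSV,TL} that concerns representations of $G_{n-1}\times G_n$, with the correspondence given by the Emerton--Helm sheaves.\footnote{The conjecture in \cite{TL} concerns a sheaf on the whole stack of bundles on the Fargues--Fontaine curve. We do not treat the non-trivial bundles, and we do not compare the Emerton--Helm sheaf with the construction of \cite{FS}.}

Along the way we show that the sheaves $\frakA_n^K$ and the coherent Springer sheaves of $\GL_n$ are maximal Cohen--Macaulay, and we compute their Ext groups. With coefficients of characteristic zero, related results are known. Ben-Zvi--Chen--Helm--Nadler \cite{BCHN} embedded the representations of $G_n$ into ind-coherent sheaves on $\Loc_n$, and Zhu \cite{Z25} showed that the tame coherent Springer sheaf lies in degree zero (see also \cite{Pr}). Hellmann \cite{Hel} compared the Iwahori invariants of $\frakA_n$ with the coherent Springer sheaf, over the regular locus and for $n=2$. More recently, Hansen--Mann \cite{HaM} proved the categorical conjecture for $\GL_n$ under a hypothesis on Eisenstein series. We do not use these results.

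The argument has a geometric half and a representation-theoretic half. Sections \ref{S: stacks} and \ref{S: RS} are geometric. We show that the relevant part of the $L$-sheaf is dual to a connective complex, a derived version of the Fitting ideal of Galois homology. We then stratify $\mH$ by the rank of the arrow, which gives a spectral analogue of the Bernstein--Zelevinsky filtration. Comparing the two descriptions shows that $(\pr_n)_*\omega_{\mW_n}$ lies in degree zero and is generated by its global sections. In Section \ref{S: EH} we interpret these sections as Whittaker functions on $G_{n-1}$ whose zeta integrals have only the poles allowed by the $L$-factor, and we prove that they form the Kirillov model of the Gelfand--Graev representation.

\section{Stacks of representations}\label{S: stacks}

The stacks in Theorem \ref{T: main} classify representations of the Weil group together with some linear algebra data. In this section, we show how to compute the cohomology of their dualizing complexes one orbit at a time.

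Throughout, $F$ is a finite extension of $\mathbb Q_p$ with residue field of order $q$, and $\La=W(\overline{\mathbb F}_\ell)$. Unadorned tensor products of modules are over $\La$. We fix an embedding $\La\subset\bC$. Our stacks are quotients of derived schemes almost of finite type over $\La$ by smooth affine groups, and $\omega$ is the dualizing complex relative to $\La$. We apply $f^!$ only to complexes that are bounded below, for which the quasi-coherent and ind-coherent theories agree (see \cite[\S 9]{Z25} for this formalism). On such complexes, direct images commute with $!$-pullbacks and with uniformly bounded below filtered colimits. The functors $f_*,f^*,f^!,\sHom,\Sym,\wedge$ are derived.

\subsection{Mapping stacks}\label{SS: mapping}
Recall from \cite[\S 3.1]{Z20} that the stack of $n$-dimensional parameters is an increasing union of open and closed substacks, each of which is the representation stack of a discrete group
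\[
\Ga=Q\rtimes\langle\Phi,\tau\mid \Phi^{-1}\tau\Phi=\tau^q\rangle .
\]
Here $Q$ is a finite quotient of the wild inertia and $\Phi$ is a geometric Frobenius. As in \emph{loc.\ cit.}, the union is regarded as an ind-stack, so a direct image from it is the direct sum of the direct images from its connected components. We fix $\Ga$ until the end of Section \ref{S: RS}.

For a smooth stack $\mY$, let $\Loc(\mY)$ be the derived stack of maps $B\Ga\to\mY$, with its evaluation map $\on{ev}:\Loc(\mY)\to\mY$. Its cotangent complex is the group homology $C_*(\Ga,\on{ev}^*\mathbb L_\mY)$. We write $\Loc_H=\Loc(BH)$ and $\Loc_n=\Loc_{\GL_n}$. If $M$ is a representation of $H$, then $\Loc(M/H)$ is the relative spectrum of $\Sym C_*(\Ga,M^\vee)$ over $\Loc_H$. The functor $\Loc$ preserves fiber products and open embeddings. We will use the following known facts.
\begin{enumerate}
\item[(L1)] $\Loc_n=\Spec R_n/\GL_n$, where $R_n$ is an ordinary reduced ring, flat and a local complete intersection of relative dimension $n^2$ over $\La$. Over $\bC$, it is the stack of Weil--Deligne representations with the given wild ramification \cite{Z20,DHKM,He20}.
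\item[(L2)] $R\Ga(\Loc_n,\mO)$ is the ring $Z_n=R_n^{\GL_n}$ in degree zero \cite[Theorems VIII.0.2 and VIII.3.6]{FS}.
\item[(L3)] $Z_n$ is a free $\La$-module. Indeed, by \cite{HM} it is the center of a finite product of blocks, so it embeds in a Hecke algebra, which is free over $\La$.
\end{enumerate}

\begin{lemma}[cf.\ {\cite[\S 2.3]{Z20}}]\label{L: omega}
For every smooth affine group $H$, the stack $\Loc_H$ is quasi-smooth and $\omega_{\Loc_H}\cong\mO$. For a vector bundle $M$ with an action of $\Ga$, the complex $C_*(\Ga,M)$ is perfect.
\end{lemma}
\begin{proof}
The group $\Ga$ is the ascending HNN extension of $\Ga_0=Q\rtimes\tau^{\bZ}$ along conjugation by $\Phi^{-1}$. So $B\Ga$ is the mapping torus of an endomorphism of $B\Ga_0$. As $C_*(\Ga_0,M)$ is the cone of $\tau-1$ on $M_Q$, the last assertion follows, and $\mX=\on{Map}(B\Ga_0,BH)$ is a smooth stack. Now $\Loc_H$ is the fixed point stack of an endomorphism of $\mX$. Thus $\Loc_H\to\mX$ is a base change of the diagonal of $\mX$, whose relative dualizing complex is $\omega_\mX^{-1}$.
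\end{proof}

\subsection{Localization along an orbit}
We call a cocharacter $\la$ of a smooth affine group $H$ \emph{contracting} if $H=L\ltimes U$, where $L$ is the centralizer of $\la$ and conjugation by $\la(z)$ contracts $U$ to the identity as $z\to0$. So the augmentation ideal of $\La[U]$ has negative weights. As $\la$ is central in $L$, every complex on $\Loc_L$ is graded by weights. Let $r:\Loc_H\to\Loc_L$ be the projection and $i$ its section.

\begin{lemma}\label{L: contraction}
Let $\mP$ be a perfect complex on $\Loc_H$ such that $i^*\mP$ has weights $\leq0$. Then $r_*\mP\to i^*\mP$ is an isomorphism in weight zero.
\end{lemma}
\begin{proof}
Write $\Loc_H=\Spec B/H$ and $\Loc_L=\Spec B_0/L$. By \cite[\S 2.2]{Z20}, $B$ is a sifted colimit of rings $\La[H^k]$, and $B_0$ is the corresponding colimit of the rings $\La[L^k]$. Hence $B$ has weights $\leq 0$, with weight zero part $B_0$. Regard $\mP$ as a perfect graded $B$-module. Its weights are bounded above, and its part of highest weight is unchanged by $-\otimes^L_BB_0$. Therefore $\mP$ has weights $\leq0$, and has the same weight zero part as $i^*\mP$. Finally, $r_*\mP=R\Ga(U,\mP)$ is the totalization of $\mP\otimes\La[U]^{\otimes\bullet}$, and this cosimplicial object is constant in weight zero.
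\end{proof}

The next statement is a form of the non-abelian localization theorem of Teleman--Woodward \cite{TW} and Halpern-Leistner \cite[\S 5]{HL}. We give a proof, since we work over $\La$ and the ambient stack need not be quasi-smooth.

\begin{prop}\label{P: localization}
Let $BH\subset\mY$ be a closed substack of a smooth stack, with normal representation $N$, and let $\mY\to BH'$ be a morphism, restricting to a homomorphism $H\to H'$. Suppose that $H$ has a contracting cocharacter $\la$ which acts on $N$ with negative weights and maps trivially to $H'$. Put $S=\Loc_H\subset\Loc(\mY)$. Then the direct image to $\Loc_{H'}$ of the local cohomology complex $\underline{R\Ga}_S(\omega_{\Loc(\mY)})$ is isomorphic to the direct image of $\mO_{\Loc_L}$.

This isomorphism commutes with multiplication by any function on $\Loc(\mY)$ whose restriction to $S$ is pulled back from $\Loc_L$.
\end{prop}
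\begin{proof}
Let $S'$ be the derived preimage of $BH$ under $\on{ev}$. The powers of the ideal of $BH$ give an increasing exhaustive filtration of $\underline{R\Ga}_S(\omega)$ with graded pieces $(\Sym^aN^\vee)^\vee\otimes\omega_{S'}$, $a\geq0$.

The map $S\to S'$ is an isomorphism on classical truncations. Its conormal complex is
\[
\mathcal N=\mathbb L_{S/S'}[-1]=\on{cone}\bigl(N^\vee\to C_*(\Ga,N^\vee)\bigr),
\]
which is perfect and lies in degrees $\leq-1$. So the fiber of $\mO_{S'}\to\mO_S$ also lies in degrees $\leq-1$ \cite[\S 25.3.6]{Lu}. Its derived powers form a filtration $\on{Fil}^b\mO_{S'}$ with graded pieces $\Sym^b\mathcal N$, and $\on{Fil}^b$ lies in degrees $\leq-b$ by Quillen's convergence theorem \cite[\S 6]{Qu}. As $\omega_{S'}$ is bounded below, it follows that $\omega_{S'}=\varinjlim_b\sHom(\mO_{S'}/\on{Fil}^b,\omega_{S'})$.

Thus $\underline{R\Ga}_S(\omega)$ is obtained by extensions and uniformly bounded below filtered colimits from the complexes
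\[
(\Sym^aN^\vee\otimes\Sym^b\mathcal N)^\vee\otimes\omega_S,\qquad a,b\geq0,
\]
on $S$. By Lemma \ref{L: omega}, $\omega_S\cong\mO_S$. So these complexes are perfect, and their restrictions to $\Loc_L$ have weights $\leq-a-b$. The homomorphism $H\to H'$ kills $\la$, hence factors through $L$, and the direct image along $\Loc_L\to\Loc_{H'}$ kills all non-zero weights. By Lemma \ref{L: contraction}, only the term $a=b=0$ contributes, and it contributes $\mO_{\Loc_L}$. The isomorphism is induced by the natural map $\omega_S\to\underline{R\Ga}_S(\omega)$, which gives the last assertion.
\end{proof}

\subsection{Coherent Springer sheaves}
For a composition $\al=(\al_1,\ldots,\al_k)$ of $n$, with zero parts allowed, let $P_\al\subset\GL_n$ be the standard parabolic subgroup and let $Z_\al=\bigotimes_i Z_{\al_i}$. Let $\mS_\al$ be the direct image of $\mO\cong\omega$ along the proper map $\Loc_{P_\al}\to\Loc_n$. It is a bounded coherent complex, on which the center of $\GL_n$ acts trivially. By Grothendieck duality,
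\begin{equation}\label{E: self dual}
\bD\mS_\al\cong\mS_\al,\qquad\text{where }\bD=\sHom(-,\mO).
\end{equation}

\begin{prop}\label{P: Ext}
We have $R\Ga(\Loc_n,\mS_\al)=Z_\al$. For any $\al$ and $\al'$, the complex $R\Hom(\mS_\al,\mS_{\al'})$ lies in degree zero.
\end{prop}
\begin{proof}
Let $\la$ be a cocharacter defining $P_\al$, with centralizer $L_\al$. The first assertion follows from Lemma \ref{L: contraction} and (L2). By duality and base change,
\[
R\Hom(\mS_\al,\mS_{\al'})=R\Ga\bigl(\Loc(P_\al\backslash\GL_n/P_{\al'}),\omega\bigr).
\]
Filter this by local cohomology along the Bruhat cells. The cell of a permutation $w$ is $BH$ with $H=P_\al\cap wP_{\al'}w^{-1}$. The cocharacter $\la$ is contracting for $H$, and the normal representation is a quotient of $\mathfrak{gl}_n/\on{Lie}P_\al$, so it has negative weights. By Proposition \ref{P: localization}, the cell contributes $R\Ga(\Loc_L,\mO)$, where $L=L_\al\cap wP_{\al'}w^{-1}$ is a parabolic subgroup of $L_\al$. This lies in degree zero by the first assertion.
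\end{proof}

\begin{definition}
A complex on $\Loc_n$ is \emph{of Springer type} if it is a direct summand of a (possibly infinite) direct sum of complexes $\mS_\al$.
\end{definition}

\section{The spectral Rankin--Selberg functor}\label{S: RS}

Let $m<n$, and let $M=\Hom(V_m,V_n)$, where $V_m$ and $V_n$ are the tautological representations. Let
\[
h=(\sfs,\sft):\ \mH=\Loc\bigl(M/(\GL_m\times\GL_n)\bigr)\longrightarrow\Loc_m\times\Loc_n,\qquad \RS=\sft_*\sfs^!.
\]
In this section, we compute the functor $\RS$ in two ways and compare the answers. We identify sheaves on $\Loc_n$ with $\GL_n$-equivariant $R_n$-modules.

\subsection{The $L$-sheaf and the Fitting ideal}\label{SS: Fitting}
Let $J\subset R_m\otimes R_n$ be the zeroth Fitting ideal of $H_0(\Ga,M^\vee)$. This module is a quotient of the coinvariants of $\Phi$, so $J$ contains the invariant function
\[
D=\det(1-\Phi\mid M)\in Z_m\otimes Z_n.
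\]
Twisting $V_m$ by the unramified character $\Phi\mapsto T^{-1}$ defines a $\bZ$-grading on $R_m$, on $Z_m$, and on the complexes $\mS_\beta$ on $\Loc_m$. For an element $f$ of a graded module, we write $f(T)=\sum f_jT^j$, where $f_j$ is the component of degree $j$. Then $D(T)=\det(1-T\Phi\mid M)$ has constant term $1$. Hence $D$ is a non-zero-divisor on every graded $R_m\otimes R_n$-module.

In the next lemma, the subscript $0$ denotes invariants under the center of $\GL_m$. The computation is of Eagon--Northcott type; see \cite{Ji} for the case of two-term complexes.

\begin{lemma}\label{L: Fitting}
There is an almost perfect complex $\mI$ on $\Loc_m\times\Loc_n$, lying in degrees $\leq0$, with the following properties.
\begin{enumerate}
\item If $\mG=\mG_0$ is bounded below, then $(h_*h^!\mG)_0=\sHom(\mI,\mG)$.
\item There is a map $\mI\to\mO$, which is an isomorphism away from the zero locus of $J$, and which maps $H^0(\mI)$ onto $J$.
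\end{enumerate}
\end{lemma}
\begin{proof}
Put $\mE=C_*(\Ga,M^\vee)$. Then $\mH$ is the complement of the Cartier divisor $\mH_\infty=\on{Proj}\Sym\mE$ in $\overline\mH=\on{Proj}\Sym(\mE\oplus\mO)$. The projection $\bar h$ from $\overline\mH$ is proper, so
\[
h_*h^!\mG=\varinjlim_k\bar h_*\bigl(\bar h^!\mG\otimes\mO(k)\bigr)=\varinjlim_k\sHom\bigl(\bar h_*\mO(-k),\mG\bigr).
\]
The center of $\GL_m$ acts on $\mE$ by scaling. It therefore acts with weight $-k$ on $\bar h_*\mO_{\mH_\infty}(-k)$, which is the cone of $\bar h_*\mO(-k-1)\to\bar h_*\mO(-k)$. So in weight zero the system is constant for $k\geq1$, and (1) holds with $\mI=(\bar h_*\mO(-1))_0$. Restriction to the zero section gives $\mI\to\mO$. Where $H^0(\mE)=0$, the divisor $\mH_\infty$ is empty and $\mI=(\Sym\mE)_0=\mO$.

Let $\mE'$ be the fiber of $M^\vee\to\mE$. It lies in degrees $\leq0$, and $H^0(\mE)$ is the cokernel of $H^0(\mE')\to M^\vee$. Let $e=mn$. Then $\overline\mH$ is closed in the $\bP^e$-bundle $\on{Proj}\Sym(M^\vee\oplus\mO)$, and $\mO_{\overline\mH}$ has the increasing Koszul filtration, with graded pieces $\wedge^j\mE'\otimes\mO(-j)[j]$ for $j\geq0$ \cite[\S\S 25.2.4--25.2.5]{Lu}. Now $R\Ga(\bP^e,\mO(-j-1))$ vanishes for $0\leq j<e$, and is free and placed in degree $e$ for $j\geq e$. So the $j$th graded piece of $\bar h_*\mO(-1)$ vanishes for $j<e$ and lies in degrees $\leq e-j$ for $j\geq e$. Hence $\bar h_*\mO(-1)$ lies in degrees $\leq0$, and its $H^0$ is a quotient of $H^0(\wedge^e\mE')\otimes\wedge^eM$.

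The zero section is given by the same construction with $\mE$ replaced by $0$, that is, with $\mE'$ replaced by $M^\vee$. By functoriality of the Koszul filtration, the resulting map $\wedge^e\mE'\otimes\wedge^eM\to\mO$ is induced by $\mE'\to M^\vee$. Its image is the ideal of maximal minors, which is $J$.
\end{proof}

For a sheaf $\mF$ on $\Loc_m$ of Springer type lying in degree zero, and an $R_n$-algebra $A$, put
\begin{equation}\label{E: def K}
\mK(\mF,A)=\bigl\{v\in D^{-1}(\mF^{\GL_m}\otimes A)\ \big|\ Jv\subset\mF\otimes A\bigr\}\subset(\mF\otimes A)[D^{-1}].
\end{equation}

\begin{prop}\label{P: left exact}
Assume that all $\mS_\beta$ on $\Loc_m$ are maximal Cohen--Macaulay sheaves in degree zero. Let $\mF$ be of Springer type on $\Loc_m$, and let $A$ be a quotient ring of $R_n$ that is perfect as an $R_n$-module. Then $\RS(\mF)\otimes^L_{R_n}A$ lies in degrees $\geq0$, and its $H^0$ is $\mK(\mF,A)$, naturally in $\mF$ and $A$.
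\end{prop}
\begin{proof}
The sheaf $\mF$ is flat over $\La$, and $\sfs^!\mF=h^!(\mF\boxtimes\mO)$. As $A$ is perfect, Lemma \ref{L: Fitting} gives
\[
\RS(\mF)\otimes^L_{R_n}A=R\Ga\bigl(\GL_m,R\Hom_{R_m\otimes R_n}(\mI,\mF\otimes A)\bigr).
\]
This lies in degrees $\geq0$, with $H^0$ equal to $\Hom(H^0(\mI),\mF\otimes A)^{\GL_m}$. The kernel of $H^0(\mI)\to J$ is killed by a power of $D$, and $D$ is a non-zero-divisor on $\mF\otimes A$. So we may replace $H^0(\mI)$ by $J$. As $D\in J$, a homomorphism $J\to\mF\otimes A$ is multiplication by a unique $v\in D^{-1}(\mF\otimes A)$. Finally $(\mF\otimes A)^{\GL_m}=\mF^{\GL_m}\otimes A$, since $R\Ga(\GL_m,\mF)$ is a flat $\La$-module in degree zero by Proposition \ref{P: Ext}.
\end{proof}

\subsection{The rank filtration}
Let $\beta$ be a composition of $m$. By base change, $\RS(\mS_\beta)$ is the direct image of the dualizing complex of $\Loc(M/(P_\beta\times\GL_n))$. The function $d=\det(\Phi\mid V_m)$ on this stack acts on $\RS(\mS_\beta)$.

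\begin{prop}\label{P: rank}
The complex $\RS(\mS_\beta)$ has a finite $d$-stable filtration with graded pieces
\[
Z_\mu\otimes\mS_{(\nu,\,n-|\nu|)},
\]
indexed by the decompositions $\beta=\mu+\nu$ into sequences of non-negative integers. The last quotient is the piece with $\mu=0$. On each piece, $d$ acts as $d'\otimes d''$, where $d''$ is an automorphism and $d'\in Z_\mu$ is a homogeneous unit of degree $-|\mu|$.
\end{prop}
\begin{proof}
Let $F_i\subset V_m$ be the standard flag of type $\beta$. The orbits of $P_\beta\times\GL_n$ on $M$ are the loci where $f|_{F_i}$ has constant rank $\nu_1+\cdots+\nu_i$ for all $i$. Order them by the sum of these ranks. Then each orbit is closed in the complement of the preceding ones, and the injective maps come last. We filter by local cohomology along the orbits.

The orbit indexed by $\nu$ has the following representative $f$. Write $V_m=V'\oplus V''$ as a sum of filtered spaces of types $\mu$ and $\nu$, and let $f$ kill $V'$ and embed $V''$ in $V_n$. Let $\la$ scale $V'$ and act trivially on $V''$ and $V_n$. The stabilizer $H$ of $f$ preserves $V'=\ker f$. So $\la$ is contracting for $H$, with $U$ the group of filtered maps $V''\to V'$ and
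\[
L=P_\mu\times P_{(\nu,\,n-|\nu|)}.
\]
The tangent space to the orbit contains $\mathfrak{gl}_n\cdot f=\Hom(V'',V_n)$. So the normal representation is a quotient of $\Hom(V',V_n)$, which has weight $-1$. Propositions \ref{P: localization} and \ref{P: Ext} now give the graded piece. On $\Loc_H$, the function $d$ is the product of the determinants of $\Phi$ on $V'$ and on $V_m/V'$.
\end{proof}

We now compare the two descriptions. Here is the main result of this section.

\begin{theorem}\label{T: spectral}
Let $\al$ be a composition of $n$.
\begin{enumerate}
\item $\mS_\al$ is a maximal Cohen--Macaulay sheaf in degree zero.
\item For $m<n$, the functor $\RS$ preserves sheaves of Springer type.
\item $\mS_\al$ is generated, as an $R_n$-module, by its $\GL_n$-invariant elements.
\end{enumerate}
\end{theorem}
\begin{proof}
We argue by induction on $n$, the case $n=0$ being trivial. So Proposition \ref{P: left exact} applies for all $m<n$. Write $\al=(\beta,n-m)$, where $\beta$ is a composition of some $m<n$. Proposition \ref{P: rank} gives a distinguished triangle
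\begin{equation}\label{E: triangle}
\mF\to\RS(\mS_\beta)\to\mS_\al\to,
\end{equation}
where $\mF$ is an iterated extension of the pieces with $\mu\neq0$. Let $x$ be a closed point of $\Spec R_n$, and let $A$ be the quotient of the local ring at $x$ by a system of parameters. As $R_n$ is Gorenstein, $A$ is a self-injective artinian ring, perfect over $R_n$.

We prove (1) by a second induction on $m$. If $m=0$, then $\mS_\al=\mO$. In general, the sheaves $\mS_{(\nu,n-|\nu|)}$ occurring in $\mF$ are maximal Cohen--Macaulay, since $|\nu|<m$. So $\mF\otimes^L_{R_n}A$ lies in degree zero, and is an iterated extension of the modules
\begin{equation}\label{E: pieces}
Z_\mu\otimes\bigl(\mS_{(\nu,\,n-|\nu|)}\otimes_{R_n}A\bigr),\qquad\mu\neq0.
\end{equation}
By Proposition \ref{P: left exact} and \eqref{E: triangle}, the complex $\mS_\al\otimes^L_{R_n}A$ lies in degrees $\geq-1$, and its $H^{-1}$ embeds $d$-equivariantly in $\mF\otimes_{R_n}A$. This $H^{-1}$ is a finite $A$-module, so it is killed by a monic polynomial in $d$ with coefficients in $A$. But $d$ acts on \eqref{E: pieces} by an automorphism of non-zero degree for the grading of $Z_\mu$, so such a polynomial acts injectively. Therefore $H^{-1}=0$. It follows that
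\[
\bD\mS_\al\otimes^L_{R_n}A=R\Hom_A(\mS_\al\otimes^L_{R_n}A,A)
\]
lies in degrees $\leq0$. As $x$ is arbitrary, Nakayama's lemma shows that $\bD\mS_\al$ lies in degrees $\leq0$. By \eqref{E: self dual}, $\mS_\al$ lies in degrees $\leq0$, and so $\mS_\al\cong\bD\mS_\al$ also lies in degrees $\geq0$. A finite module over a Gorenstein ring whose derived dual lies in degree zero is maximal Cohen--Macaulay. This proves (1).

By (L3), the graded pieces in Proposition \ref{P: rank} are direct sums of sheaves $\mS_{\al'}$. By Proposition \ref{P: Ext}, the filtration splits. This proves (2).

In particular, \eqref{E: triangle} splits. Composing a splitting with multiplication by $D$, we obtain a $\GL_n$-equivariant map
\[
\mS_\al\to\RS(\mS_\beta)=\mK(\mS_\beta,R_n)\xrightarrow{\ D\ }Z_\beta\otimes R_n.
\]
By Proposition \ref{P: left exact}, it remains injective after applying $-\otimes_{R_n}A$. Choosing a basis of $Z_\beta$, we obtain an equivariant map $\mS_\al\to R_n^k$ with the same property, for all $x$. Since $A$ is self-injective, the dual map $A^k\to\bD\mS_\al\otimes_{R_n}A$ is surjective. By Nakayama's lemma, $R_n^k\to\bD\mS_\al\cong\mS_\al$ is surjective. This proves (3).
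\end{proof}

\begin{remark}
For $\al=(1,\ldots,1)$, parts (1) and (3) are analogues for $\Loc_n$ of Haiman's theorem on the isospectral Hilbert scheme \cite{Ha} and of Ginzburg's theorem on the isospectral commuting variety \cite{Gi}. The proof above is independent of these. It uses that $\Loc_m$, unlike the derived commuting stack, is classical.
\end{remark}

\section{The Emerton--Helm sheaf}\label{S: EH}

In this section, we prove Theorem \ref{T: main}. We now let $\Ga$ vary. A sheaf on the full stack is said to be of Springer type if it is so on each connected component.

\subsection{Whittaker models in families}
Fix a non-trivial character $\psi:F\to\La^\times$, and regard it as a character of the upper unipotent subgroup $U_n\subset G_n$. Let $\Whit_n=c\text{-}\mathrm{ind}_{U_n}^{G_n}\psi$. We embed $G_m$ in $G_n$ by $g\mapsto\on{diag}(g,1)$. For a complex Weil--Deligne representation $V$ of dimension $n$, let $\pi(V)$ be the irreducible representation that corresponds to $V\otimes|\cdot|^{(1-n)/2}$ under the unitarily normalized local Langlands correspondence \cite{HT,Hen}, where $|\Phi|=q^{-1}$.\footnote{This normalization commutes with automorphisms of $\bC$, so no square root of $q$ is needed in $\La$. The other conventions in the literature differ from it by an unramified twist, or by the automorphism $g\mapsto{}^tg^{-1}$ of $G_n$. They give the same underlying sheaf $\frakA_n$.}

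Let $A$ be a noetherian $\La$-algebra, and let $\pi$ be an admissible finitely generated $A[G_n]$-module whose $(U_n,\psi)$-coinvariants are free of rank one. Its Whittaker model $\Wh(\pi)$ is its image in the space of $A$-valued Whittaker functions on $G_n$. One calls $\pi$ \emph{co-Whittaker} if every non-zero quotient of $\pi$ has non-zero $(U_n,\psi)$-coinvariants. We recall the following results. In (2), $Z_n$ and $\Whit_n$ refer to one component and the corresponding block.

\begin{theorem}\label{T: inputs}
\begin{enumerate}
\item \textup{(\cite{He20,HM})} The connected components of $\Loc_n$ correspond to the blocks of smooth $\La[G_n]$-modules. The ring of functions on a component is the center of the block, and a function $z$ acts on $\pi(V)$ by $z(V)$.
\item \textup{(\cite{He16})} The representation $\Whit_n$ is projective. For a noetherian $Z_n$-algebra $A$, the module $\Whit_n\otimes_{Z_n}A$ is co-Whittaker, and it surjects onto every co-Whittaker $A[G_n]$-module on which the center acts through $Z_n\to A$.
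\item \textup{(\cite[Theorem 1.1]{MM})} For $A$ and $\pi$ as above, not necessarily co-Whittaker, restriction of functions to $G_{n-1}$ is injective on $\Wh(\pi)$.
\end{enumerate}
\end{theorem}

We fix a generator of the $(U_n,\psi)$-coinvariants in each block of $\Whit_n$. This realizes $\Whit_n$ as a space of $Z_n$-valued Whittaker functions. The realization is injective, and remains so modulo $\ell$, because every non-zero subrepresentation of $\Whit_n$ or $\Whit_n/\ell$ has the Whittaker functional $\phi\mapsto\phi(1)$.

\begin{definition}
The Emerton--Helm sheaf is $\frakA_n=\Wh(\Whit_n\otimes_{Z_n}R_n)$, that is, the $R_n$-span of these $Z_n$-valued functions, with its natural $\GL_n$-equivariant structure.
\end{definition}

Over a field, the Whittaker model of a co-Whittaker module is its irreducible generic quotient. As $R_n$ is reduced, $\frakA_n$ is therefore the image of $\Whit_n\otimes_{Z_n}R_n$ in the product of these quotients $\pi_\eta$ over the generic points $\eta$ of $\Spec R_n$. This is the usual definition \cite{He16,Hel}.

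If $x$ is a smooth closed point of $\Spec(R_n\otimes\bC)$, then $H^2(\Ga,\on{ad}V_x)=0$. So the adjoint $L$-factor is regular at $1$, and $\pi(V_x)$ is generic. Whenever $\pi(V_x)$ is generic, the specializations at $x$ of the functions in $\frakA_n$ span $\Wh(\pi(V_x))$.

The space $\Whit_n$ is graded, the part of degree $j$ consisting of the functions supported where $\det$ has valuation $j$. As the Langlands correspondence is compatible with twisting, $\Whit_n$ is a graded module for the grading of $Z_n$ from \S\ref{SS: Fitting}. The kernel of $\Whit_n\otimes_{Z_n}R_n\to\frakA_n$ is the largest $G_n$-submodule with vanishing $(U_n,\psi)$-coinvariants. It is stable under the action of $\La^\times$ given by the grading. As $\La$ has infinite residue field, it is a graded submodule. So $\frakA_n$ is graded.

\subsection{Zeta integrals}\label{SS: zeta}
From now on, $m=n-1\geq1$. The symbols $R_n$, $Z_n$, $\Whit_n$, $\frakA_n$ refer to a fixed connected component of $\Loc_n$. For $m$, we take the direct sum over all components; each element involves only finitely many of them. Until the end of \S\ref{SS: walls}, we assume the following induction hypothesis.
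\begin{equation}\tag{$\ast_m$}
\frakA_m\text{ is of Springer type, and }\frakA_m^{\GL_m}=\Whit_m.
\end{equation}
Write $\mK(A)=\mK(\frakA_m,A)$. By Proposition \ref{P: left exact} and Theorem \ref{T: spectral},
\begin{equation}\label{E: RS=K}
\RS(\frakA_m)=\mK(R_n)\quad\text{is of Springer type}.
\end{equation}
An element $v=\phi/D$ of $\mK(A)$ has an expansion $\phi(T)/D(T)=\sum v_jT^j$ in $(\Whit_m\otimes A)((T))$, with $v_j$ of degree $j$. We identify $v$ with the smooth $A$-valued Whittaker function $\sum v_j$ on $G_m$.

We recall the results of \cite[\S 2.7]{JPSS} in this notation. For an irreducible generic complex representation $\sigma$ of $G_m$, there is a non-zero map $\Whit_m\otimes\bC\to\sigma$, unique up to a scalar, which we denote by $\phi\mapsto\phi_\sigma$. It is the transpose of the Whittaker model of $\sigma^\vee$, and it is also given by specializing $Z_m$-valued functions. In particular, these maps are jointly injective.

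Let $\Pi$ be an irreducible generic representation of $G_r$ with $r>m$, and let $W\in\Wh(\Pi)$. By smoothness of $W$, the last row of $g$ is bounded on the support of $W|_{G_m}$, and the part of $W|_{G_m}$ of each degree $j$ is compactly supported modulo $U_m$ and vanishes for $j\ll0$. So $W|_{G_m}$ defines a series $W(T)\in(\Whit_m\otimes\bC)((T))$. Let $w_r$ be the antidiagonal permutation matrix, put $\widetilde W(g)=W(w_r{}^tg^{-1})$, and define a function $W^\dagger$ on $G_m$ by
\[
W^\dagger(w_m{}^tg^{-1})=|\det g|^{m+1-r}\int\widetilde W\left(\begin{pmatrix}g&&\\ x&1_{r-m-1}&\\ &&1\end{pmatrix}\begin{pmatrix}1_m&\\ &w_{r-m}\end{pmatrix}\right)dx.
\]
It defines a series $W^\dagger(T)$ in $T^{-1}$. Every element of $\Whit_m\otimes\bC$ is of the form $W^\dagger$, because the Kirillov model of $\Pi^\vee$ contains all functions that are compactly supported modulo $U_{r-1}$. For $r=m+1$, we simply have $W^\dagger(g)=W\left(\begin{smallmatrix}0&1\\ g&0\end{smallmatrix}\right)$.

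Put $T=q^{(r-m)/2-s}$. The pairings of $W(T)_\sigma$ with vectors of $\sigma^\vee$ are the Rankin--Selberg zeta integrals, and
\begin{gather}
W(T)_\sigma\in L(s,\Pi\times\sigma^\vee)\cdot\sigma[T^{\pm1}],\label{E: L}\\
W^\dagger(T)_\sigma=\omega_\sigma(-1)^{r-1}\gamma(s,\Pi\times\sigma^\vee,\psi)\,W(T)_\sigma\label{E: FE}
\end{gather}
as rational functions of $T$, where $\omega_\sigma$ is the central character.

Now suppose that $\Pi=\pi(V_x)$ and $\sigma=\pi(V_y)$, for complex points $x$ of $\Spec R_n$ and $y$ of $\Spec R_m$. Let $I$ be the kernel of $\Ga\to\Phi^{\bZ}$. With our normalization,
\[
L(s,\Pi\times\sigma^\vee)^{-1}=\det\bigl(1-T\Phi\mid\Hom(V_y,V_x)^{I}\bigr).
\]
As Fitting ideals commute with base change, it follows that
\begin{equation}\label{E: Fitt=L}
\text{the } f(T)(y,x),\ f\in J,\text{ generate the ideal }L(s,\Pi\times\sigma^\vee)^{-1}\,\bC[T^{\pm1}].
\end{equation}

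\begin{prop}\label{P: inclusion}
Restriction of functions to $G_m$ defines an injective map $\frakA_n\to\mK(R_n)$.
\end{prop}
\begin{proof}
Let $W\in\frakA_n$. As above, it defines a series $W(T)\in(\Whit_m\otimes R_n)((T))$, whose coefficients are fixed by one open subgroup of $G_m$. Let $f\in J$. By \eqref{E: L} and \eqref{E: Fitt=L}, the series $f(T)W(T)\in(\frakA_m\otimes R_n)((T))$ specializes to a Laurent polynomial at every smooth complex point $(y,x)$. A complex variety is not a countable union of nowhere dense closed subsets. So the degrees of these Laurent polynomials are bounded on a Zariski dense set of points. An element of $\frakA_m\otimes R_n$ is determined by its values on $G_m$, which lie in the reduced ring $R_m\otimes R_n\otimes\bC$. Hence $f(T)W(T)$ is a Laurent polynomial.

Taking $f=D$, we see that $W|_{G_m}$ is the expansion of some $v=\phi/D$. Taking general $f$, and putting $T=1$ in $f(T)\phi(T)=D(T)\cdot f(T)W(T)$, we see that $fv\in\frakA_m\otimes R_n$. Injectivity follows from Theorem \ref{T: inputs} (3).
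\end{proof}

\subsection{Tempered representations}
In this subsection, we prove the converse at tempered points.

\begin{prop}\label{P: tempered}
Let $x:R_n\to\bC$ be a point such that $\pi=\pi(V_x)$ is tempered. Then every element of $\mK(\bC)$ is the restriction to $G_m$ of an element of $\Wh(\pi)$.
\end{prop}

The idea is to construct a vector in the unitary completion of $\pi$, and to prove that it is smooth by means of the functional equation. It comes from the construction of the essential vector in \cite{JPSS81,Ja}.

We work in one block of complex representations of $G_m$. Let $Z$ be its center and $\mC$ the corresponding summand of $\Whit_m\otimes\bC$. For a semisimple smooth representation $\varphi$ of the Weil group, define $\Delta_\varphi\in Z$ by
\[
\Delta_\varphi(y)=\det\bigl(1-\Phi\mid\Hom_{I_F}(V_y^{\mathrm{ss}},\varphi)\bigr),
\]
where $I_F$ is the inertia group. Its component of lowest degree is $1$, and its component of highest degree is a unit. Let $\mC'$ be the localization of $\mC$ at all the $\Delta_\varphi$. Each $v\in\mC'$ defines two Whittaker functions $v^+$ and $v^-$ on $G_m$, by expanding $v(T)$ in powers of $T$ and of $T^{-1}$ respectively.

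Gamma factors depend only on cuspidal supports. So if $\Pi$ has the same cuspidal support as $\pi(\varphi)$, the factor in \eqref{E: FE} is the value at $\sigma$ of $\gamma_\varphi(T)$, where
\begin{equation}\label{E: gamma}
\gamma_\varphi=u_\varphi\,\Delta_\varphi\big/\Delta_{\varphi\otimes|\cdot|^{-1}}
\end{equation}
for a homogeneous unit $u_\varphi\in Z$.

\begin{lemma}\label{L: support}
Let $v\in\mC'$. The last row of $g$ is bounded on the support of $v^+$, and the first column of $g^{-1}$ is bounded on the support of $v^-$.
\end{lemma}
\begin{proof}
Write $v=\phi/\Delta_\varphi$ with $\varphi\neq0$. For $k>m$, let $\varphi_k=\bigoplus_{0\leq i<k}\varphi\otimes|\cdot|^{-i}$, and let $\Pi$ be the irreducible generic representation with the cuspidal support of $\pi(\varphi_k)$. By \eqref{E: gamma}, $\gamma_{\varphi_k}$ is a unit times $\Delta_\varphi/\Delta_{\varphi\otimes|\cdot|^{-k}}$. Since $W^\dagger$ can be any element of $\mC$, the functional equation shows that there is $W\in\Wh(\Pi)$ with
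\[
W|_{G_m}=\bigl(\Delta_{\varphi\otimes|\cdot|^{-k}}\cdot v\bigr)^+.
\]
So the last row is bounded on the support of this function. Now $\Delta_{\varphi\otimes|\cdot|^{-k}}$ is the value of the polynomial $\Delta_\varphi(T)$ at $T=q^k$. By interpolation, the constant term $1$ is a finite linear combination of these values for $k>m$. This proves the first assertion.

The map $\phi\mapsto\widetilde\phi$ reverses the grading, replaces $\psi$ by $\psi^{-1}$, and carries $\Delta_\varphi$ to a unit times $\Delta_{\varphi'}$, for a twist $\varphi'$ of $\varphi^\vee$. So the second assertion follows from the first.
\end{proof}

Let $L^2=L^2(U_m\backslash G_m,\psi)$. By the Plancherel theorem for this space (\cite{Be88}, \cite[\S 6.3]{SV}), the maps $\phi\mapsto\phi_\sigma$, suitably normalized, extend to an isometric embedding of $L^2$ in a direct integral $\int^\oplus\sigma\,d\sigma$ over tempered representations.

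\begin{lemma}\label{L: convergence}
Let $v\in\mC'$. Suppose that, for all tempered $\sigma$, the rational function $v(T)_\sigma$ has no pole in $0<|T|<q^{1/2}$ (resp.\ in $q^{-1/2}<|T|<\infty$). Then $v^+$ (resp.\ $v^-$) belongs to $L^2$, and its component at almost every $\sigma$ is $v(1)_\sigma$.
\end{lemma}
\begin{proof}
We treat $v^+=\sum v_j$; the other case is symmetric. Write $v=\phi/\Delta_\varphi$, where $\phi$ has degrees in $[j_0,j_1]$. Let $\delta_\sigma(T)$ be the product of those factors $1-aT$ of $\Delta_\varphi(T)_\sigma$ for which $|a|\leq q^{-1/2}$. By assumption, $\delta_\sigma(T)v(T)_\sigma$ is a Laurent polynomial, with degrees in $[j_0,j_1]$. Its coefficients are bounded by a constant times $\sum_{i\leq j_1}\|(v_i)_\sigma\|$. Dividing by $\delta_\sigma(T)$, we obtain
\[
\|(v_j)_\sigma\|\leq Cq^{-j/4}\sum_{j_0\leq i\leq j_1}\|(v_i)_\sigma\|,
\]
with $C$ independent of $\sigma$ and $j$. Integrating over $\sigma$ shows that $\sum v_j$ converges in $L^2$.
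\end{proof}

\begin{proof}[Proof of Proposition \ref{P: tempered}]
Let $v\in\mK(\bC)$ lie in our block, and let $\varphi=V_x^{\mathrm{ss}}$ and $\gamma=\gamma_\varphi$. Over $\bC$, the invariants of $I_F$ in the Weil--Deligne representation $M$ form a $\Ga$-stable direct summand, and its complement does not contribute to $H_0(\Ga,M^\vee)$. Hence $\Delta_\varphi$ belongs to the specialization of $J$ at $x$. So $\Delta_\varphi v\in\frakA_m^{\GL_m}\otimes\bC$, and $v\in\mC'$. By \eqref{E: Fitt=L},
\[
v(T)_\sigma\in L(s,\pi\times\sigma^\vee)\cdot\sigma[T^{\pm1}],\qquad(\gamma v)(T)_\sigma\in L(1-s,\pi^\vee\times\sigma)\cdot\sigma[T^{\pm1}].
\]
The $L$-factor of a pair of tempered representations has no pole for $\on{Re}s>0$. So by Lemma \ref{L: convergence}, $v^+$ and $(\gamma v)^-$ belong to $L^2$, with components $v(1)_\sigma$ and $\gamma(1)_\sigma v(1)_\sigma$.

Let $\hat\pi$ be the unitary completion of $\pi$. By Bernstein's theorem \cite{Be84}, the $L^2$-norm of $W|_{G_m}$ is finite and $G_n$-invariant on $\Wh(\pi)$. So $W\mapsto W|_{G_m}$ extends to an isomorphism $\hat\pi\to L^2$, $\xi\mapsto\xi'$. Applying the same theorem to $\pi^\vee$, we see that $W\mapsto W^\dagger$ extends to an isomorphism $\xi\mapsto\xi^\dagger$. If $\xi'=\phi\in\mC$, then $\xi\in\pi$, and $\xi^\dagger=(\gamma\phi)^-$ by \eqref{E: FE}. So $\xi^\dagger_\sigma=\gamma(1)_\sigma\xi'_\sigma$ for almost all $\sigma$. By continuity, this holds whenever $\xi'$ is in the closure of $\mC$.

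Now take $\xi$ with $\xi'=v^+$. Then $\xi^\dagger=(\gamma v)^-$. The element $\left(\begin{smallmatrix}1_m&b\\0&1\end{smallmatrix}\right)$ multiplies $\xi'(g)$ by $\psi((gb)_m)$, and the element $\left(\begin{smallmatrix}1_m&0\\c&1\end{smallmatrix}\right)$ multiplies $\xi^\dagger(g)$ by $\psi((cg^{-1})_1)$. By Lemma \ref{L: support}, $\xi$ is fixed by these elements for small $b$ and $c$. It is also fixed by open subgroups of $G_m$ and of the center of $G_n$. So $\xi$ is a smooth vector, that is, $\xi\in\pi$.
\end{proof}

\subsection{Reducibility in codimension one}\label{SS: walls}
We next pass from tempered points to the whole Bernstein variety. In this subsection, $Z$ is a factor of $Z_n\otimes\bC$, the center of a block of complex representations of $G_n$. We write $\mC$ for the corresponding summand of $\Whit_n\otimes\bC$, regarded as a space of $Z$-valued functions on $G_m$.

The ring $Z$ is regular, and $\Spec Z$ is the quotient by a finite group of a torus, which parametrizes the unramified twists $(\rho_1,\ldots,\rho_k)$ of a cuspidal support \cite{BD}. The universal induced representation $\rho_1\times\cdots\times\rho_k$ over this torus is a projective generator of the block, and it is flat over $Z$. So all projective objects are flat over $Z$. In particular, for an open compact subgroup $K$, both $\mC^K$ and the summand $H_{K,Z}$ of the Hecke algebra of $K$ are finite projective $Z$-modules.

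By \cite{Ze}, $\rho_1\times\cdots\times\rho_k$ is reducible exactly along the hypersurfaces $\rho_j\cong\rho_i\otimes|\det|$. We call the generic points of their images in $\Spec Z$ \emph{walls}. At a point where the induced representation is irreducible, the fiber of $\mC$ is absolutely irreducible, since all its constituents are generic and only one of them can be.

Let $\frakp$ be a prime of height one in $Z$, and let $\varpi$ be a uniformizer of $Z_\frakp$. Put $\mM=\mC\otimes_ZZ_\frakp$, and let $\mM'\subset\mM[1/\varpi]$ consist of the functions with values in $Z_\frakp$.

\begin{lemma}\label{L: walls}
\begin{enumerate}
\item We have $\varpi\mM'\subset\mM$. If $\frakp$ is not a wall, then $\mM'=\mM$.
\item If $K$ is small enough (depending only on the block), every $Z_\frakp$-linear endomorphism of $\mM^K$ that preserves $\varpi\mM'^K$ comes from $H_{K,Z}\otimes_ZZ_\frakp$.
\end{enumerate}
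\end{lemma}
\begin{proof}
Take $K$ so small that taking $K$-invariants is an equivalence from the block to $H_{K,Z}$-modules. If $\frakp$ is not a wall, $\mM/\varpi$ is absolutely irreducible. Then (1) follows from Theorem \ref{T: inputs} (3), and (2) from Burnside's theorem and Nakayama's lemma.

Let $\frakp$ be a wall, say along $\rho_2\cong\rho_1\otimes|\det|$. The $\rho_i$ are pairwise non-isomorphic there, so the torus is \'etale over $\Spec Z$. We may therefore extend scalars to its local ring, which still has uniformizer $\varpi$. Consider the two representations $\rho_1\times\rho_2\times\rho_3\times\cdots$ and $\rho_2\times\rho_1\times\rho_3\times\cdots$ over this ring. Their reductions are non-split of length two, with the same two absolutely irreducible constituents in opposite orders, and exactly one constituent is generic \cite{Ze}. Call them $E$ and $E'$, where $E/\varpi$ has generic cosocle. The standard intertwining operators $a:E\to E'$ and $a':E'\to E$ are regular at the wall. By Shahidi's formula for the Plancherel measure \cite{Sh}, $aa'$ has a simple zero there, so it is $\varpi$ times a unit.

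Neither $a$ nor $a'$ is an isomorphism. So $a$ is non-zero modulo $\varpi$, and its cokernel is the non-generic constituent. Hence $a$ is an isomorphism on $(U_n,\psi)$-coinvariants. By Nakayama's lemma, $E$ is co-Whittaker. So $\mM$ surjects onto $E$ by Theorem \ref{T: inputs} (2), and this map is an isomorphism because $\mM[1/\varpi]$ is irreducible. Thus $a$ identifies $E'$ with a lattice between $\mM$ and $\mM'$. As $E'/\varpi$ has generic socle, it is its own Whittaker model, and so it embeds in the functions on $G_m$ by Theorem \ref{T: inputs} (3). Therefore $E'=\mM'$. Since $\varpi E'\subset aE$, this proves (1).

The stabilizer $\mathfrak H$ of $\mM^K$ and $\mM'^K$ is a hereditary order, whose radical $\mathfrak r$ satisfies $\mathfrak r^2=\varpi\mathfrak H$. The Hecke algebra surjects onto $\mathfrak H/\mathfrak r$, since the two constituents are not isomorphic. The bimodule $\mathfrak r/\mathfrak r^2$ is the sum of two non-isomorphic simple bimodules. If the image of the Hecke algebra in $\mathfrak H/\mathfrak r^2$ did not contain both, then one of $E/\varpi$ and $E'/\varpi$ would be semisimple. So it is all of $\mathfrak H/\varpi$, and (2) follows from Nakayama's lemma.
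\end{proof}

\begin{prop}\label{P: invariants}
Restriction to $G_m$ defines an isomorphism $\Whit_n\cong\mK(R_n)^{\GL_n}$.
\end{prop}
\begin{proof}
Let $v\in\mK(R_n)^{\GL_n}$. It is a $Z_n$-valued function on $G_m$. We first show that its image in each factor $Z$ belongs to $\mC$.

Let $Y$ be either $\Spec Z$ or the closure of a wall. Then $Y$ is the image of the torus of unramified twists of a square-integrable representation of a Levi subgroup: a cuspidal one in the first case, and one with a single Steinberg factor of length two in the second. The unitary twists induce irreducibly to tempered representations. By Proposition \ref{P: tempered}, at each corresponding point of $Y$, the specialization of $v$ is the specialization of an element of $\mC$. A compact torus is not contained in a countable union of proper subvarieties of its complexification. So there is a single $K$ such that, at a Zariski dense set of points of $Y$, the function $v$ lies in the span of a fixed finite set of generators of $\mC^K$. By considering minors, the same holds at the generic point of $Y$.

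Taking $Y=\Spec Z$, we find that $v\in\mC^K\otimes_Z\on{Frac}Z$. So $v\in\mM'$ for every prime $\frakp$ of height one. If $\frakp$ is a wall, taking $Y$ to be its closure, we find that $v\in\mM+\varpi\mM'$. By Lemma \ref{L: walls}, $v\in\mM$ in all cases. As $\mC^K$ is projective over the normal domain $Z$, we conclude that $v\in\mC$.

Thus $v\in\Whit_n\otimes\bC$. Applying a $\La[1/\ell]$-linear retraction $\bC\to\La[1/\ell]$, we get $v\in\Whit_n[1/\ell]$. Finally, $\Whit_n/\ell$ is its own Whittaker model over $Z_n/\ell$, so it embeds in the $Z_n/\ell$-valued functions on $G_m$ by Theorem \ref{T: inputs} (3). As $v$ takes values in $Z_n$, it belongs to $\Whit_n$.
\end{proof}

\subsection{The Braverman--Finkelberg formula}
We can now prove Theorem \ref{T: main}, in the following more precise form.

\begin{theorem}\label{T: precise}
For every $n\geq1$, the sheaf $\frakA_n$ is of Springer type, $\frakA_n^{\GL_n}=\Whit_n$, and restriction of Whittaker functions to $G_{n-1}$ is a $G_{n-1}$-equivariant isomorphism
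\[
\frakA_n\cong\mK(\frakA_{n-1},R_n)=\sft_*\sfs^!\frakA_{n-1}.
\]
Consequently, $\frakA_n\cong(\pr_n)_*\omega_{\mW_n}$.
\end{theorem}
\begin{proof}
For $n=1$ we have $\frakA_0=\La$ and $\frakA_1=\mO\cong\omega_{\Loc_1}$, and the theorem is local class field theory. Let $n\geq2$, and assume $(\ast_{n-1})$. By Proposition \ref{P: inclusion}, $\frakA_n$ is an equivariant $R_n$-submodule of $\mK(R_n)$. By Proposition \ref{P: invariants}, it contains all the invariant elements. By \eqref{E: RS=K} and Theorem \ref{T: spectral} (3), these generate $\mK(R_n)$. So $\frakA_n=\mK(R_n)$, and $(\ast_n)$ holds.

Finally, $\mW_n=\mW_{n-1}\times_{\Loc_{n-1}}\mH$. So by base change,
\[
(\pr_n)_*\omega_{\mW_n}=\sft_*\sfs^!(\pr_{n-1})_*\omega_{\mW_{n-1}},
\]
and the last assertion follows by induction.
\end{proof}

\begin{example}
For $n=2$, the filtration of Proposition \ref{P: rank} is an exact sequence
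\[
0\to C_c^\infty(F^\times,\La)\otimes\mO\to(\pr_2)_*\omega_{\mW_2}\to\mS_{(1,1)}\to0,
\]
whose outer terms come from the zero map and from the injective maps $V_1\to V_2$. Theorem \ref{T: precise} identifies it with the classical sequence in which the Kirillov model is an extension of the Jacquet module by the compactly supported functions. Compare \cite{TL}, where the outer terms of the analogous sequence for the Hecke period are matched.
\end{example}

\begin{remark}
Apart from the choices made in defining the stacks, the isomorphisms depend only on $\psi$ and on the Whittaker functionals used to rigidify the sheaves $\frakA_i$. We assume that $F$ has characteristic zero because the references for Theorem \ref{T: inputs} (1) and (2) do. In Sections \ref{S: stacks} and \ref{S: RS}, this assumption enters only through the reference given for (L3).
\end{remark}

\begin{cor}\label{C: MCM}
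For a pro-$p$ open subgroup $K\subset G_n$, the coherent sheaf $\frakA_n^K$ is maximal Cohen--Macaulay, and $\bD\frakA_n^K\cong\frakA_n^{{}^tK}$.
\end{cor}
\begin{proof}
The sheaf $\frakA_n^K$ is coherent and of Springer type, so it is a summand of a finite sum of sheaves $\mS_\al$. This gives the first assertion.

We claim that $\frakA_n$ consists of all smooth $R_n$-valued Whittaker functions $W$ that lie in $\Wh(\pi_\eta)$ at every generic point $\eta$. Indeed, for such $W$ there is a non-zero-divisor $f\in R_n$ with $fW\in\frakA_n$. By Proposition \ref{P: left exact}, $\frakA_n/f=\mK(R_n/f)$ is a space of $R_n/f$-valued functions. So $fW$ vanishes in it, and $W\in\frakA_n$.

On the other hand, restriction to $\Whit_n$ identifies the smooth $R_n$-linear dual of $\frakA_n$ with the space of smooth $R_n$-valued $\psi^{-1}$-Whittaker functions that lie in the Whittaker model of $\pi_\eta^\vee$ at every $\eta$. The map $W\mapsto\widetilde W$ exchanges these two spaces, and intertwines $g$ with ${}^tg^{-1}$.
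\end{proof}

\subsection{The Rankin--Selberg period}
In this last subsection, we deduce \eqref{E: intro period}. We need to recover the Hecke algebra from $\frakA_n$. In characteristic zero, the corresponding statement for the functor of Ben-Zvi--Chen--Helm--Nadler is proved in \cite{BCHN}.

\begin{lemma}\label{L: faithful}
Let $k=\bC$ or $\overline{\mathbb F}_\ell$. If $f\in C_c^\infty(G_n,k)$ acts by zero on $c\text{-}\mathrm{ind}_{U_n}^{G_n}\psi\otimes k$, then $f=0$.
\end{lemma}
\begin{proof}
Let $N_j\subset U_n$ be the subgroup of matrices whose first $j$ columns are those of the identity. We show by induction on $j$ that $\int_{N_j}f(xuy)\psi(u)\,du=0$ for all $x,y\in G_n$. For $j=1$ this is the assumption, and for $j=n$ it is the conclusion. We have $N_j=F^j\ltimes N_{j+1}$, and $G_j$ normalizes $N_{j+1}$ and preserves $\psi|_{N_{j+1}}$. Conjugating the statement for $j$ by $G_j$, we see that the Fourier transform of the function $c\mapsto\int_{N_{j+1}}f(xcuy)\psi(u)\,du$ on $F^j$ vanishes away from the origin. Being locally constant, it vanishes identically.
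\end{proof}

\begin{theorem}\label{T: period}
Let $\mL=(\sfs,\sft)_*\omega_\mH$ be the $L$-sheaf on $\Loc_{n-1}\times\Loc_n$, and let $K\subset G_n$ and $K'\subset G_{n-1}$ be pro-$p$ open subgroups. Then
\[
R\Hom_{\Loc_{n-1}\times\Loc_n}\bigl(\bD\frakA_{n-1}^{K'}\boxtimes\frakA_n^K,\ \mL\bigr)\cong C_c(K'\backslash G_n/K,\La),
\]
compatibly with the actions of the two Hecke algebras.
\end{theorem}
\begin{proof}
By adjunction and duality, the left side is $R\Hom(\frakA_n^K,\sft_*\sfs^!\frakA_{n-1}^{K'})$. By Theorem \ref{T: precise}, this is $R\Hom(\frakA_n^K,\frakA_n)^{K'}$, which lies in degree zero by Proposition \ref{P: Ext}. It remains to show that the action of $G_n$ induces an isomorphism $C_c(G_n/K,\La)\cong\Hom(\frakA_n^K,\frakA_n)$. Working in one block and using idempotents, it is enough to show that the Hecke algebra $H_K$ of the block maps isomorphically to $\End(\frakA_n^K)$ for all small $K$. Injectivity follows from Lemma \ref{L: faithful}.

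Let $\theta\in\End(\frakA_n^K)$. It preserves the invariants $\Whit_n^K$, and is determined by its action on them. We use the notation of \S\ref{SS: walls}, and claim that $\theta$ preserves $\varpi\mM'^K$ for every $\frakp$. This is clear if $\frakp$ is not a wall. Over a wall, the parameters of the generic representations form a family of dimension $k-1$, whose general member has an automorphism group of dimension $k-1$. Their conjugates therefore fill out a set of dimension $n^2$. So some generic point $\eta$ of $\Spec(R_n\otimes\bC)$ lies over $\frakp$. The kernel of $\mM^K\to\frakA_n^K\otimes_{R_n}k(\eta)$ consists of the functions that vanish modulo $\frakp$, so it equals $\varpi\mM'^K$. This proves the claim.

By Lemma \ref{L: walls} (2), $\theta$ comes from $H_{K,Z}\otimes_ZZ_\frakp$ for every $\frakp$ of height one. As $H_{K,Z}$ is projective over $Z$ and acts faithfully, $\theta$ comes from $H_{K,Z}$. Thus $\theta\in H_K\otimes\bC$, and hence $\theta\in H_K[1/\ell]$. Since $\theta$ preserves $\Whit_n^K$, Lemma \ref{L: faithful} for $k=\overline{\mathbb F}_\ell$ shows that $\theta\in H_K$.
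\end{proof}

\end{document}
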